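\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\sa}{\mathsf a}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\title{The sharp regularity for uniqueness under a one-sided bound\\ in hyperbolic systems of conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

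\begin{document}
\maketitle

\begin{abstract}
Ghoshal, Jana and Koumatos proved that, for a system of conservation laws with a convex entropy, a bounded solution in $B^{\alpha,\infty}_q$ which satisfies a one-sided bound is unique among dissipative solutions, provided $\alpha>1/2$ and $q$ is large enough. We determine all exponents for which this principle is valid. It holds for every such system if and only if
\[
\alpha>\max\{1/q,\ 3-2\sqrt2\}.
\]
In particular the critical H\"older exponent is $3-2\sqrt2=0.1715\ldots$, well below the Onsager exponent $1/3$. Regularity is needed in space only, and the fluxes are subject to no growth condition. Uniqueness follows from a self-improving commutator estimate. It fails at $\alpha=1/q$ because of a shock, and at $\alpha=3-2\sqrt2$ by convex integration, even among solutions which satisfy the local entropy inequality.
\end{abstract}

\tableofcontents

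\section{Introduction}

Let $\T^d$ be the unit torus and $\Omega=(0,T)\times\T^d$. We study the system
\begin{equation}\label{eq:sys}
\pa_tA(U)+\pa_kF_k(U)=0\quad\text{in }\Omega,
\end{equation}
where $U$ takes values in the closure of an open set $\cO\subset\R^m$ and $k$ is summed from $1$ to $d$. The system is assumed to have an entropy $H$ with fluxes $Q_k$ and multiplier $G$, that is,
\begin{equation}\label{eq:pair}
DH=G^TDA,\qquad DQ_k=G^TDF_k,\qquad DG^TDA>0\quad\text{on }\cO.
\end{equation}
The last condition says that $H$ has positive definite Hessian as a function of $A(U)$. Entropy solutions are the weak solutions with
\begin{equation}\label{eq:local}
\pa_tH(U)+\pa_kQ_k(U)\le0,
\end{equation}
while for dissipative solutions one only asks that the total entropy does not increase.

By the relative entropy method of Dafermos \cite{Daf79} and DiPerna \cite{DiP}, a Lipschitz solution is the only dissipative solution with its initial data. Without some such hypothesis uniqueness is false. Convex integration has produced non-unique entropy solutions of the isentropic Euler system which are bounded \cite{DS10} or H\"older continuous \cite{GK}, and recently of a one-dimensional $p$-system \cite{Krupa}. See \cite{CVY,MQ} for continuous solutions on which \eqref{eq:local} is not imposed.

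It is therefore natural to ask how far the Lipschitz hypothesis can be weakened. For isentropic Euler, Feireisl, Ghoshal and Jana \cite{FGJ} replaced it by a one-sided bound on the velocity gradient together with Besov regularity of order $\alpha>1/2$. This was extended to the complete Euler system in \cite{GJ} and to flows with vacuum in \cite{GJW}. The work closest to ours is that of Ghoshal, Jana and Koumatos \cite[Theorem 3.1]{GJK}. They formulated the one-sided bound for a general system, see \eqref{OSC} below, and proved uniqueness in $B^{\alpha,\infty}_q$ for $\alpha>1/2$, with $q>2$ determined by the growth of the nonlinearities. The Onsager exponent $1/3$, above which entropy is conserved \cite{CET,GMS}, was reached for Euler systems in \cite{GJ,GJinc}, but only when \emph{both} solutions have this regularity. We know of no result for general systems below $1/2$ in which the competitor is an arbitrary dissipative solution.

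In this article we find the exact range of exponents. Put
\[
\alpha_*=3-2\sqrt2.
\]
Theorem \ref{thm:main} gives uniqueness and stability whenever $\alpha>\max\{1/q,\alpha_*\}$. Theorem \ref{thm:sharp} gives a counterexample for every other pair $(\alpha,q)$, the endpoints included. In particular the one-sided bound alone does not imply uniqueness, even for continuous solutions. The optimality concerns the class of all systems, which is the setting of \cite{GJK}. A particular system may need less regularity.

The exponent $1/2$ comes from estimating a commutator at scale $\e$ by $\e^{2\alpha-1}$, without using the one-sided bound. We use that this bound makes certain combinations of derivatives of $G(\bar U)$ measures, where $\bar U$ is the regular solution. Up to these measures and an invertible matrix factor, the commutator is the mollification of a \emph{linear} expression $w$ in the derivatives of $G(\bar U)$. Comparing two scales then turns a bound on $w$ into a new one. The new bound is always better exactly when $\alpha^2-6\alpha+1<0$, that is, when $\alpha>\alpha_*$. When this inequality fails, the interaction between the two scales can be realised by a Nash iteration.

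Several tools are borrowed. We use Godunov's potentials \cite{God}, the commutator of Constantin, E and Titi \cite{CET}, and a dyadic telescoping argument from the theory of rough equations \cite{OW,MW}. The end of the uniqueness proof follows Vol'pert's chain rule \cite{Vol} and Kruzhkov's doubling of variables \cite{Kru}. The H\"older example adapts the methods of Nash \cite{Nash} and of De Lellis and Sz\'ekelyhidi \cite{DS10,DS13}.

Section \ref{sec:prelim} contains the assumptions and two lemmas. The main results are stated in Section \ref{sec:main}, where uniqueness is proved. Section \ref{sec:appl} treats two physical systems, and Section \ref{sec:examples} constructs the counterexamples.

\section{Notation and preliminaries}\label{sec:prelim}

We write $z=(t,x)$, $\pa_0=\pa_t$, $F_0=A$ and $Q_0=H$. A repeated index $\nu$ is summed from $0$ to $d$.

\begin{assumption}\label{ass}\leavevmode
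\begin{description}
\item[(H0)] $\cO$ and $A(\cO)$ are open and convex, and $A$ is a diffeomorphism between them. The maps $A,F_k,H,G$ belong to $C^2(\cO)$ and satisfy \eqref{eq:pair}. The maps $A,F_k,H$ are continuous on $\overline\cO$.
\item[(H1)] $H(\xi)\ge c|A(\xi)|^p-C$ for some $p>1$ and $c,C>0$.
\end{description}
\end{assumption}

These are the regularity and coercivity hypotheses of \cite{GJK}, where $G\in C^2$ is used in the commutator estimate. The growth hypotheses (H2) of that paper are not needed.

\begin{definition}
Let $H(U_0)\in L^1(\T^d)$. A map $U:\Omega\to\overline\cO$ is a \emph{dissipative solution} with data $U_0$ if $F_\nu(U)\in L^1(\Omega)$ for all $\nu$, if
\begin{equation}\label{eq:weak}
\int_{\T^d}(A(U)\cdot\Psi)(\tau)-\int_{\T^d}A(U_0)\cdot\Psi(0)=\int_0^\tau\!\!\int_{\T^d}F_\nu(U)\cdot\pa_\nu\Psi
\end{equation}
for all $\Psi\in C^1(\overline\Omega)$ and a.e.\ $\tau$, and if for a.e.\ $s<\tau$
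\begin{equation}\label{eq:diss}
\int_{\T^d}H(U(\tau))\le\int_{\T^d}H(U(s))\le\int_{\T^d}H(U_0).
\end{equation}
\end{definition}

\begin{definition}
Let $0<\alpha<1$ and $1\le q\le\infty$. A bounded function $g$ on $\Omega$ belongs to $\mathcal B^\alpha_q$ if, for every compact interval $I\subset(0,T)$,
\[
\sup_{0\ne h\in\R^d}|h|^{-\alpha}\|g(t,x+h)-g(t,x)\|_{L^q(I\times\T^d)}<\infty.
\]
\end{definition}

Only spatial increments appear here. So $\mathcal B^\alpha_q$ contains the bounded functions in the space-time class $B^{\alpha,\infty}_q$ of \cite{GJK}, and those in $L^q_{loc}(0,T;B^{\alpha,\infty}_q(\T^d))$.

For $\xi\in\overline\cO$ and $\bar\xi\in\cO$, the relative entropy and relative fluxes are
\begin{align*}
H(\xi|\bar\xi)&=H(\xi)-H(\bar\xi)-G(\bar\xi)\cdot(A(\xi)-A(\bar\xi)),\\
F_k(\xi|\bar\xi)&=F_k(\xi)-F_k(\bar\xi)-DF_k(\bar\xi)DA(\bar\xi)^{-1}(A(\xi)-A(\bar\xi)).
\end{align*}
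By convexity, $H(\xi|\bar\xi)>0$ unless $\xi=\bar\xi$, and $H(\xi|\bar\xi)\gtrsim|\xi-\bar\xi|^2$ on compact subsets of $\cO$; see \cite[Section 2]{GJK}. The one-sided condition of \cite{GJK} on a solution $\bar U$ is that, for some $b\in L^1(0,T)$,
\begin{equation}\label{OSC}\tag{OSC}
\pa_kG(\bar U)\cdot F_k(\xi|\bar\xi)+b(t)H(\xi|\bar\xi)\ge0\quad\text{in }\mathcal D'(\Omega),\quad\text{for all }\xi\in\overline\cO,\ \bar\xi\in\cO.
\end{equation}
We may and do take $b\ge0$.

Since $G\circ A^{-1}$ is the gradient of a function with positive definite Hessian on a convex set, $G$ is a $C^2$ diffeomorphism onto an open set $\mathcal V$. Define potentials on $\mathcal V$ by $\psi_\nu\circ G=G\cdot F_\nu-Q_\nu$. By \eqref{eq:pair}, $D\psi_\nu=F_\nu\circ G^{-1}$, so $\psi_\nu\in C^3(\mathcal V)$. Set
\[
\sa=D^2\psi_0>0,\qquad J_\nu=\sa^{-1}D^2\psi_\nu .
\]
Then, for $V=G(\bar\xi)$,
\begin{equation}\label{eq:J}
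J_\nu(V)^T=DF_\nu(\bar\xi)DA(\bar\xi)^{-1},\qquad H(\xi|\bar\xi)=H(\xi)-V\cdot A(\xi)+\psi_0(V).
\end{equation}

We use a space-time mollifier adapted to dyadic scales, as in \cite{MW}. Let $\omega$ be a smooth probability density supported in the unit ball of $\R^{1+d}$, and let $\omega^\ell=\ell^{-d-1}\omega(\cdot/\ell)$. The infinite convolution $\zeta^\ell=\omega^{\ell/2}*\omega^{\ell/4}*\cdots$ is a smooth probability density supported in $\{|z|\le\ell\}$, and it is the rescaling of $\zeta^1$. Writing $g_\ell=g*\zeta^\ell$, we have
\begin{equation}\label{eq:semigroup}
g_{2\ell}=g_\ell*\omega^\ell .
\end{equation}
The scales $\ell,\delta,\e$ are always small powers of $2$. In Sections \ref{sec:prelim} and \ref{sec:main}, an estimate in which no domain is shown is asserted on $I\times\T^d$ for every compact $I\subset(0,T)$, with constants depending on $I$. We abbreviate $\|\cdot\|_r=\|\cdot\|_{L^r}$.

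\begin{lemma}\label{lem:time}
Let $\bar U\in\mathcal B^\alpha_q$ solve \eqref{eq:sys} and take values in a compact set $K\subset\cO$, and let $\alpha>\max\{1/q,\alpha_*\}$. Then there are $n\in[3,3+2\sqrt2)$ and $\sigma\in(0,1)$ such that $v=G(\bar U)$ satisfies
\begin{equation}\label{eq:incr}
\int|v(z+h)-v(z)|^n\,dz\lesssim|h|^{1+\sigma}\quad\text{for small }h\in\R^{1+d}.
\end{equation}
\end{lemma}

\begin{proof}
As $1/\alpha_*=3+2\sqrt2$, there is $q_1\le q$ with $1/\alpha<q_1<3+2\sqrt2$. Take $n=\max\{q_1,3\}$ and $0<\sigma<\min\{1,\alpha q_1-1\}$. Since $\bar U$ is bounded, \eqref{eq:incr} holds for spatial increments of $\bar U$, and hence for those of $v$, $u=A(\bar U)$ and $F_k(\bar U)$. Let $u^\tau$ be a mollification of $u$ in space at scale $\tau$. By \eqref{eq:sys}, $\pa_tu^\tau=-\pa_kF_k(\bar U)^\tau$, so
\[
\|u-u^\tau\|_n+\tau\|\pa_tu^\tau\|_n\lesssim\tau^{(1+\sigma)/n}.
\]
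This bounds time increments of $u$ of length $\tau$, and $v$ is a Lipschitz function of $u$.
\end{proof}

We shall use the following fact \cite{CF,CTZ}: if the divergence of a bounded vector field in $\R^{1+d}$ is a Radon measure $\mu$, then $|\mu|$ vanishes on sets of zero Hausdorff measure $\mathcal H^d$.

\begin{lemma}\label{lem:leb}
Let $v$ be bounded and satisfy \eqref{eq:incr}, and let the Radon measure $\mu$ be the space-time divergence of a bounded field. Then $|\mu|$-a.e.\ point is a Lebesgue point of $v$. If $\tilde v$ denotes the Lebesgue value and $g\in C(\R^m)$, then
\[
g(v_\ell)\mu_\ell-(g(\tilde v)\mu)_\ell\to0\quad\text{in }L^1_{loc}(\Omega).
\]
\end{lemma}

\begin{proof}
For a dyadic cube $D$ of side $\ell$, let $o(D)$ be the mean of $|v(z)-v(z')|^n$ over $3D\times3D$. By \eqref{eq:incr}, $\sum_Do(D)\lesssim\ell^{\sigma-d}$. Hence at most $C\ell^{\sigma/2-d}$ cubes of side $\ell$ have $o(D)>\ell^{\sigma/2}$. Since $\sum_\ell\ell^{\sigma/2}<\infty$, the points lying in infinitely many such cubes form an $\mathcal H^d$-null set. At any other point the mean oscillation of $v$ on the nested cubes $3D$ decays geometrically, so it is a Lebesgue point. This proves the first claim.

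The $L^1$ norm in the second claim is at most
\[
\int\sup_{|z-z'|\le\ell}\big|g(v_\ell(z))-g(\tilde v(z'))\big|\,d|\mu|(z').
\]
The integrand is bounded and tends to zero at every Lebesgue point $z'$.
\end{proof}

\section{Main result}\label{sec:main}

\begin{theorem}\label{thm:main}
Assume (H0) and (H1). Let $U,\bar U$ be dissipative solutions of \eqref{eq:sys} with data $U_0,\bar U_0$, where $\bar U$ and $\bar U_0$ take values in a compact set $K\subset\cO$. Suppose that
\begin{enumerate}
\item $\bar U\in\mathcal B^\alpha_q$, where
\begin{equation}\label{eq:range}
\alpha>\max\{1/q,\ 3-2\sqrt2\};
\end{equation}
\item $\bar U$ satisfies \eqref{OSC}.
\end{enumerate}
Then, for a.e.\ $\tau\in(0,T)$,
\begin{equation}\label{eq:stab}
\int_{\T^d}H(U|\bar U)(\tau)\le\exp\Big(\int_0^\tau b\Big)\int_{\T^d}H(U_0|\bar U_0).
\end{equation}
In particular, $U=\bar U$ a.e.\ if $U_0=\bar U_0$.
\end{theorem}

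\begin{theorem}\label{thm:sharp}
If $\alpha\in(0,1)$ and $q\in[1,\infty]$ violate \eqref{eq:range}, the uniqueness statement of Theorem \ref{thm:main} is false. More precisely, in each case below there is a system with $A(U)=U$, $\cO$ a ball, and $F_k,H$ smooth with $D^2H>0$ near $\overline\cO$. It has two dissipative solutions $U\neq\bar U$ with the same data and with values in a compact subset of $\cO$.
\begin{enumerate}
\item[(a)] Here $d=1$ and $m=2$. Both solutions are piecewise smooth and satisfy \eqref{eq:local}. Moreover $\bar U\in B^{\alpha,\infty}_q(\Omega)$ whenever $\alpha\le1/q$, and $\bar U$ satisfies \eqref{OSC} with constant $b$.
\item[(b)] Here $d=3$. Both solutions satisfy \eqref{eq:local} with equality. Moreover $\bar U$ is independent of time, belongs to $C^{0,\alpha_*}(\T^3)$, and satisfies \eqref{OSC} with $b=0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} contains \cite[Theorem 3.1]{GJK}, where $\alpha>1/2$ and $q>2$. It also removes the growth conditions, the Besov regularity in time and the continuity in time assumed there. The examples of Theorem \ref{thm:sharp} satisfy every hypothesis of that theorem except the restriction on $(\alpha,q)$.
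\end{remark}

Theorem \ref{thm:sharp} is proved in Section \ref{sec:examples}. For the rest of this section, $\bar U$ is as in Theorem \ref{thm:main}, $v=G(\bar U)$, and $n,\sigma$ are given by Lemma \ref{lem:time}.

We first split the equation into a linear part and a part controlled by \eqref{OSC}. Fix $\xi_0\in\cO$ and $V_0=G(\xi_0)$. Let $\mathcal S\subset(\R^m)^d$ be the span of the vectors $(F_k(\xi|\xi_0))_{k=1}^d$ for $\xi\in\cO$, and choose among them a basis $S^i=(F_k(\xi_i|\xi_0))_k$. Define the distributions
\[
\mu^i=S^i_k\cdot\pa_kv,\qquad w=J_\nu(V_0)\pa_\nu v .
\]
By \eqref{OSC}, $\mu^i+bH(\xi_i|\xi_0)\ge0$, so each $\mu^i$ is a Radon measure.

Differentiating $F_k(\xi|\xi_0)$ with respect to $A(\xi)$ and using \eqref{eq:J}, we see that $\big((J_k(V)-J_k(V_0))^Te\big)_k\in\mathcal S$ for all $V\in\mathcal V$ and $e\in\R^m$. Write this vector as $\sum_i(\beta_i(V)\cdot e)S^i$, with $\beta_i:\mathcal V\to\R^m$ continuous. Since $J_0$ is the identity, it follows that
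\begin{equation}\label{eq:E}
J_\nu(v_\ell)\pa_\nu v_\ell=E^\ell,\qquad\text{where}\quad E^\ell:=w_\ell+\sum_i\beta_i(v_\ell)\mu^i_\ell,
\end{equation}
at every point where $v_\ell\in\mathcal V$.

The set $\mathcal V$ need not be convex, so $v_\ell$ may leave it. Choose an open set $\mathcal N\supset G(K)$ and $\varphi\in C_c^\infty(\mathcal V;[0,1])$ with $\varphi=1$ on $\mathcal N$. From now on, replace $\psi_\nu$, $\beta_i$ and $\sa$ by $\varphi\psi_\nu$, $\varphi\beta_i$ and $\varphi\sa+(1-\varphi)\mathrm{Id}$. These are defined on $\R^m$, and $\sa$ is bounded, Lipschitz and uniformly positive definite. By \eqref{eq:incr}, the set $\Omega_\ell=\{v_\ell\notin\mathcal N\}$ has measure
\begin{equation}\label{eq:bad}
|\Omega_\ell|\lesssim\|v_\ell-v\|_n^n\lesssim\ell^{1+\sigma}.
\end{equation}

Let $R^\ell_\nu=D\psi_\nu(v_\ell)-(D\psi_\nu(v))_\ell$. Equation \eqref{eq:sys} reads $\pa_\nu D\psi_\nu(v)=0$. Hence $\pa_\nu R^\ell_\nu=\pa_\nu D\psi_\nu(v_\ell)$, and this equals $\sa(v_\ell)E^\ell$ outside $\Omega_\ell$. Both expressions are $O(1/\ell)$ everywhere, so
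\begin{equation}\label{eq:basic}
\|\sa(v_\ell)E^\ell-\pa_\nu R^\ell_\nu\|_1\lesssim\ell^\sigma.
\end{equation}
Taylor expansion at $v_\ell(z)$ gives, as in \cite{CET}, $|R^\ell(z)|\lesssim\int\zeta^\ell(h)|v(z-h)-v_\ell(z)|^2dh$. Therefore
\begin{equation}\label{eq:R}
\int|R^\ell|^{n/2}\lesssim\ell^{1+\sigma}.
\end{equation}

The next proposition is the only place where $n<3+2\sqrt2$ is used.

\begin{proposition}\label{prop:measure}
The distribution $w$ is a Radon measure on $\Omega$.
\end{proposition}

\begin{proof}
For $r\ge1$ consider the statement
\begin{equation}\tag{$\mathrm P_r$}
\int|\e w_\e|^r\lesssim\e\quad\text{for all small }\e .
\end{equation}
By \eqref{eq:incr}, $(\mathrm P_n)$ holds. Since $\e w_\e$ is bounded, $(\mathrm P_r)$ implies $(\mathrm P_{\tilde r})$ for $\tilde r>r$. We must prove $(\mathrm P_1)$.

\emph{Step 1: comparison of two scales.} Set $X^\ell=\sa(v_\ell)w_\ell$, so that $|w_\ell|\lesssim|X^\ell|$. As the $\mu^i$ are measures, \eqref{eq:basic} gives
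\[
X^\ell=\pa_\nu R^\ell_\nu+e^\ell,\qquad\|e^\ell\|_1\lesssim1 .
\]
By \eqref{eq:semigroup},
\[
c^\ell(z):=(X^{2\ell}-X^\ell*\omega^\ell)(z)=\int\omega^\ell(h)\big[\sa(v_{2\ell}(z))-\sa(v_\ell(z-h))\big]w_\ell(z-h)\,dh .
\]
Let $n'=n/(n-1)$, assume $(\mathrm P_r)$ for some $r\in[n',n]$, and define $s\ge1$ by $1/s=1/r+1/n$. H\"older's inequality and \eqref{eq:incr} yield
\begin{equation}\label{eq:c}
\|c^\ell\|_s\lesssim\ell^{(1+\sigma)/n}\,\ell^{1/r-1}=\ell^{1/s-1+\sigma/n}.
\end{equation}
For $\ell<\e$ let $\Theta^\ell=\omega^\ell*\omega^{2\ell}*\dots*\omega^{\e/2}$, and let $\Theta^\e$ be the Dirac mass. These are probability measures supported in $\{|z|\le\e\}$, and $\|\nabla\Theta^\ell\|_{L^1}\lesssim1/\e$ for $\ell<\e$. For any $\delta<\e$, telescoping gives
\begin{equation}\label{eq:tele}
\e X^\e=\underbrace{R^\delta_\nu*\e\pa_\nu\Theta^\delta}_{g_1}
+\underbrace{\e\sum_{\delta\le\ell<\e}c^\ell*\Theta^{2\ell}}_{g_2}
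+\underbrace{\e\,e^\delta*\Theta^\delta}_{g_3}.
\end{equation}
By \eqref{eq:R} we have $\int|g_1|^{n/2}\lesssim\delta$. Also $\int|g_3|\lesssim\e$.

\emph{Step 2: improvement of the exponent.} Let $r>n'$, so that $s>1$. Summing \eqref{eq:c} gives $\int|g_2|^s\lesssim\e^s\delta^{1-s}$. By Chebyshev's inequality, for $0<\lambda\le1$,
\[
|\{|\e X^\e|>\lambda\}|\lesssim\delta\lambda^{-n/2}+\e^s\delta^{1-s}\lambda^{-s}+\e\lambda^{-1}.
\]
The left side does not depend on $\delta$. Choose $\delta\in(\e\lambda^\kappa/4,\e\lambda^\kappa/2]$ with $\kappa=\frac n{2r}-\frac12\ge0$. Since $s(1+\kappa)=n/2$, the first two terms are both comparable to $\e\lambda^{-\Phi(r)}$, where
\[
\Phi(r)=\frac n2-\kappa=\frac{n+1}2-\frac n{2r}.
\]
They dominate the third term, because $\Phi(r)>\Phi(n')=1$. As $\e X^\e$ is bounded, integration in $\lambda$ gives $(\mathrm P_{\tilde r})$ for every $\tilde r>\Phi(r)$. Now
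\[
r-\Phi(r)=r+\frac n{2r}-\frac{n+1}2\ge\sqrt{2n}-\frac{n+1}2>0,
\]
the last inequality being equivalent to $n^2-6n+1<0$. So the exponent can be lowered by a fixed amount as long as it exceeds $n'$. After finitely many steps we obtain $(\mathrm P_{n'})$.

\emph{Step 3: conclusion.} For $r=n'$ we have $s=1$, and \eqref{eq:c} gives $\|g_2\|_1\lesssim\e\sum_\ell\ell^{\sigma/n}\lesssim\e$, uniformly in $\delta$. Let $\delta\to0$ in \eqref{eq:tele}. Then $g_1\to0$ in $L^1$, and $(\mathrm P_1)$ follows.
\end{proof}

\begin{proposition}\label{prop:kru}
For every $\xi\in\overline\cO$,
\begin{equation}\label{eq:kru}
\pa_\nu\big[v\cdot F_\nu(\xi)-\psi_\nu(v)\big]+b\big[H(\xi)-v\cdot A(\xi)+\psi_0(v)\big]\ge0\quad\text{in }\mathcal D'(\Omega).
\end{equation}
\end{proposition}

\begin{proof}
The $\mu^i$ and the components of $w$ are Radon measures and divergences of bounded fields. So Lemma \ref{lem:leb} applies to them. The measure $E=w+\sum_i\beta_i(\tilde v)\mu^i$ is well defined, and
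\[
E^\ell-E*\zeta^\ell\to0,\qquad\sa(v_\ell)E^\ell-(\sa(\tilde v)E)*\zeta^\ell\to0\qquad\text{in }L^1_{loc}.
\]
By \eqref{eq:basic} and \eqref{eq:R}, $\sa(v_\ell)E^\ell\to0$ in $\mathcal D'$. Hence $\sa(\tilde v)E=0$. As $\sa$ is invertible, $E=0$, and therefore $E^\ell\to0$ strongly in $L^1_{loc}$.

At a point outside $\Omega_\ell$ put $\bar\xi=G^{-1}(v_\ell)$. By \eqref{eq:J}, \eqref{eq:E} and the mollification of \eqref{OSC},
\begin{align*}
\pa_\nu\big[v_\ell\cdot F_\nu(\xi)-\psi_\nu(v_\ell)\big]&=\pa_\nu v_\ell\cdot(F_\nu(\xi)-F_\nu(\bar\xi))\\
&=E^\ell\cdot(A(\xi)-A(\bar\xi))+\pa_kv_\ell\cdot F_k(\xi|\bar\xi)\\
&\ge-C_\xi|E^\ell|-b_\ell\big[H(\xi)-v_\ell\cdot A(\xi)+\psi_0(v_\ell)\big].
\end{align*}
On $\Omega_\ell$ the first and last expressions are $O(1/\ell)$, since $b\in L^1$ depends only on time. By \eqref{eq:bad} the inequality between them holds everywhere, up to an error of size $O(\ell^\sigma)$ in $L^1$. Letting $\ell\to0$ gives \eqref{eq:kru}.
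\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The mollification of \eqref{eq:kru} holds at every point $z$ and for every $\xi$. So we may take $\xi=U(z)$:
\[
\pa_\nu v_\ell\cdot F_\nu(U)-\pa_\nu(\psi_\nu(v))_\ell+b_\ell H(U)-(bv)_\ell\cdot A(U)+(b\psi_0(v))_\ell\ge0 .
\]
Integrate over $(s,\tau)\times\T^d$ and use \eqref{eq:weak} with $\Psi=v_\ell$. For a.e.\ $0<s<\tau<T$ we get
\[
\Big[\int_{\T^d}(\psi_0(v))_\ell-v_\ell\cdot A(U)\Big]_s^\tau\le\int_s^\tau\!\!\int_{\T^d}b_\ell H(U)-(bv)_\ell\cdot A(U)+(b\psi_0(v))_\ell .
\]
By \eqref{eq:diss} and (H1), $H(U)\in L^\infty(0,T;L^1)$ and $A(U)\in L^\infty(0,T;L^p)$. Moreover $v_\ell\to v$ and $(bv)_\ell\to bv$ in $L^1_{loc}(0,T;L^{p'})$, and likewise with $\psi_0(v)$ in place of $v$. We can thus pass to the limit along a subsequence, for a.e.\ $s$ and $\tau$. Adding \eqref{eq:diss} and using \eqref{eq:J}, we find that $\mathcal E(t)=\int_{\T^d}H(U|\bar U)(t)$ satisfies
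\begin{equation}\label{eq:gron}
\mathcal E(\tau)\le\mathcal E(s)+\int_s^\tau b\,\mathcal E .
\end{equation}

Now let $s\to0$ outside a null set. By \eqref{eq:weak}, $A(U(s))\rightharpoonup A(U_0)$ and $A(\bar U(s))\rightharpoonup A(\bar U_0)$ in $L^p$. By \eqref{eq:diss} for $\bar U$,
\[
\int_{\T^d}H(\bar U(s)|\bar U_0)\le-\int_{\T^d}G(\bar U_0)\cdot\big(A(\bar U(s))-A(\bar U_0)\big)\to0 .
\]
Hence $v(s)\to G(\bar U_0)$ in $L^r$ for all $r<\infty$. Together with \eqref{eq:J} and \eqref{eq:diss} for $U$, this gives $\limsup_{s\to0}\mathcal E(s)\le\int H(U_0|\bar U_0)$. Gr\"onwall's lemma applied to \eqref{eq:gron} yields \eqref{eq:stab}.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Isentropic Euler system}
For $\gamma>1$, the system
\[
\pa_t\rho+\dv(\rho u)=0,\qquad\pa_t(\rho u)+\dv(\rho u\otimes u)+\nabla\rho^\gamma=0
\]
satisfies (H0) and (H1) on $\{\rho>0\}$, with the energy as entropy. Condition \eqref{OSC} follows from a bound $\nabla\bar u+\nabla\bar u^T\ge-D(t)\mathrm{Id}$ with $D\in L^1(0,T)$; see \cite[Section 4.1]{GJK}. Consider a bounded dissipative solution with this bound and with density bounded away from zero. By Theorem \ref{thm:main}, it is unique among dissipative solutions if it lies in $L^3_{loc}(0,T;B^{\alpha,\infty}_3)$ with $\alpha>1/3$, or in $L^\infty_{loc}(0,T;C^{0,\alpha})$ with $\alpha>\alpha_*$. In \cite{FGJ,GJK} the requirement is $\alpha>1/2$ and $q\ge4\gamma/(\gamma-1)$.

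\subsection{Convex elasticity}
The system $\pa_tu=\dv\Sigma(F)$, $\pa_tF=\nabla u$, with $\Sigma=DW$ and $W\in C^3(\R^{d\times d})$ uniformly convex, satisfies (H0) and (H1) with $H=\frac12|u|^2+W(F)$. Theorem \ref{thm:main} applies, in the range \eqref{eq:range}, to bounded dissipative solutions with $\nabla\bar u:\Sigma(\xi|\bar\xi)\le b(t)W(\xi|\bar\xi)$ for all matrices $\xi,\bar\xi$. No upper bound on the growth of $W$ is needed.

\section{Examples showing that the exponents are sharp}\label{sec:examples}

Both systems are defined by their potentials. Given smooth functions $\psi_\nu(V)$ with $D^2\psi_0>0$, set
\begin{equation}\label{eq:god}
U=D\psi_0(V),\qquad F_k=D\psi_k(V),\qquad Q_\nu=V\cdot D\psi_\nu(V)-\psi_\nu(V),\qquad H=Q_0 .
\end{equation}
Let $\cO$ be a ball near whose closure $D\psi_0$ has a smooth inverse. Then Assumption \ref{ass} holds with $A(U)=U$ and $G(U)=V$. The growth conditions of \cite{GJK} hold too, since all these functions are bounded on $\cO$.

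\subsection{A shock which satisfies the one-sided condition}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(a)]
For $V\in\R^2$ let
\[
\psi_0=\tfrac12|V|^2+\tfrac12\sin V_1\sin V_2,\qquad\psi_1=\tfrac12\int_0^{V_1}\big(V_2+\tfrac12\sin s\cos V_2\big)^2ds .
\]
Since $\frac12\le D^2\psi_0\le\frac32$, \eqref{eq:god} defines a system on all of $\R^2$. The first component of its flux $F$ is $U_2^2/2$. As $\psi_0$ is even and $\psi_1$ is odd, $F$ is even in $U$ and $Q_1$ is odd. Let $U^-$ be the state corresponding to $V^-=(-\pi,0)$. One computes
\[
Q_1(U^-)=\pi/16,\qquad D^2\psi_1(V^-)=\operatorname{diag}(0,-7\pi/8).
\]
Thus $DF=D^2\psi_1(D^2\psi_0)^{-1}$ has a simple negative eigenvalue $\lambda(U)$ near $U^-$. Let $\gamma$ be an integral curve of its eigenvector field with $\gamma(0)=U^-$.

Choose odd functions $\bar W_0,W_0\in C_c^\infty(\R;\R^2)$ which agree on $[-\frac12,\frac12]$ and satisfy $\bar W_0=U^-$ and $W_0=\gamma(\theta_0)$ near $x=\frac12$. Here $\theta_0$ is smooth, zero for $x\le\frac12$ and positive for $x>\frac12$. For symmetrisable systems, smooth solutions exist for a short time, are unique, and have finite speed of propagation \cite{Kato}, \cite[Chapter V]{Daf}. Let $\bar W,W$ be the solutions with these data. By uniqueness they are odd in $x$.

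Near $(t,x)=(0,\frac12)$ we have $\bar W=U^-$, while $W=\gamma(\theta)$ is the simple wave with $\pa_t\theta+\lambda(\gamma(\theta))\pa_x\theta=0$. There $\theta>0$ to the right of the line $x=\frac12+\lambda(U^-)t$, and this line enters $\{x<\frac12\}$.

Let $\bar U,U$ be the periodic extensions of the restrictions of $\bar W,W$ to $|x|<\frac12$. They are different and have the same data. Take $T$ small and $\cO$ a large ball. At $x=\frac12$ each solution jumps from a state $U_l$ near $U^-$ to $-U_l$. The Rankine--Hugoniot condition with speed zero holds because $F$ is even. The entropy production is $-2Q_1(U_l)<0$. So both solutions satisfy \eqref{eq:local} and are dissipative.

Finally, $\pa_xG(\bar U)$ is the sum of a bounded function and $(2\pi,0)\,\delta_{x=1/2}$. We have
\[
(2\pi,0)\cdot F(\xi|\bar\xi)=\pi(\xi_2-\bar\xi_2)^2\ge0,\qquad|F(\xi|\bar\xi)|\lesssim H(\xi|\bar\xi)\quad\text{on }\overline\cO .
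\]
Hence \eqref{OSC} holds with constant $b$. Being bounded and of bounded variation, $\bar U$ lies in $B^{\alpha,\infty}_q(\Omega)$ for $\alpha\le1/q$.
\end{proof}

\subsection{A non-unique solution of class $C^{0,3-2\sqrt2}$}

In this subsection all sums are written out. Except in $\bar U$ and $\bar\xi$, a bar denotes complex conjugation. We regard $\C^N$ as a real Euclidean space with $a\cdot b=\re\sum a_k\bar b_k$, and $e_1,e_2$ is the standard basis of $\C^2$.

We build a stationary solution as a sum of waves of increasing frequency. The second solution switches these waves off, from the highest frequencies downwards, and stores the entropy so released in auxiliary unknowns $Z$.

\subsubsection{The system}
For $y,p\in\C^2$ set
\begin{gather*}
f_1(y)=(2y_1+\bar y_1^2,\ y_1),\qquad f_2(y)=(y_2,\ 2y_2+\bar y_2^2),\qquad f_3=0,\\
M(y)p=(2p_1+p_2+2\bar y_1\bar p_1,\ p_1+2p_2+2\bar y_2\bar p_2).
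\end{gather*}
The real-linear map $M(y)$ is symmetric, $M(y)\ge1-2|y|$, and $Df_k(y)h=M(y)(h_ke_k)$ for $k=1,2$.

Let $S^l=(S^l_1,S^l_2)$, $l=1,\dots,16$, be the vectors of an orthonormal basis of $\C^2\times\C^2\cong\R^8$ together with their negatives, and put $S^l_3=0$. Let $(n_{l1},n_{l2},n_{l3})$ be $(5,3,7)$ for $l=2$ and $(3,5,7)$ otherwise, so that $n_{11}=n_{22}=3$. Let $\Gamma=640$. For $V=(y,p,Z)\in\C^2\times\C^2\times\C^{16}$ and $k=1,2,3$, define
\begin{gather*}
\psi_0=\tfrac12|y|^2+\tfrac12p\cdot M(y)p+\tfrac12|Z|^2,\\
\psi_k=p\cdot\big(f_k(y)+s_k(Z)\big)+\sum_l\frac{\re Z_l^{n_{lk}}}{n_{lk}},\qquad s_k(Z)=\Gamma\sum_l|Z_l|^2S^l_k .
\end{gather*}
The conserved variable is $U=(u,P,Z)$, with $u_k=y_k+\bar p_k^2$ and $P=M(y)p$. Let $\cO$ be a small ball centred at $0$. On it, $(y,p)$ is a smooth function of $(u,P)$, with $|p|\le2|P|$ and $|u-y|\le4|P|^2$. The system \eqref{eq:god} is
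\begin{align}
\pa_tu_k+\pa_kP_k&=0,\qquad k=1,2,\label{eq:u}\\
\pa_tP+\sum_k\pa_k\big(f_k(y)+s_k(Z)\big)&=0,\label{eq:P}\\
\pa_tZ_l+\sum_k\pa_k\big(2\Gamma(p\cdot S^l_k)Z_l+\bar Z_l^{\,n_{lk}-1}\big)&=0,\qquad l=1,\dots,16.\label{eq:Z}
\end{align}
With the convention $y_3=P_3=0$, its entropy pair is
\begin{equation}\label{eq:HQ}
\begin{aligned}
H&=\tfrac12|u|^2+H_1+\tfrac12|Z|^2,\qquad H_1:=\tfrac12p\cdot P-\tfrac12|u-y|^2\le|P|^2,\\
Q_k&=y_k\cdot P_k+2p\cdot s_k(Z)+\sum_l\big(1-n_{lk}^{-1}\big)\re Z_l^{n_{lk}} .
\end{aligned}
\end{equation}

Suppose that $Y:\T^2\to\C^2$ is continuous and small, and that
\begin{equation}\label{eq:static}
\pa_1f_1(Y)+\pa_2f_2(Y)=0 .
\end{equation}
Then $\bar U=(Y(x_1,x_2),0,0)$ is a stationary solution with $Q_k(\bar U)=0$, so \eqref{eq:local} holds with equality. Moreover $G(\bar U)=(Y,0,0)$, and the flux in \eqref{eq:u} is linear in $U$. Hence $\sum_k\pa_kG(\bar U)\cdot F_k(\xi|\bar\xi)=0$, and \eqref{OSC} holds with $b=0$.

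\subsubsection{The stationary solution}
Let $\vartheta=1+1/\sqrt2$. For a large number $\Lambda$ and $j\ge0$ put
\[
\Lambda_j=\Lambda^{\vartheta^j},\qquad\lambda_j=\lceil\Lambda_j\rceil,\qquad a_j=10^4\Lambda_j^{-\alpha_*}.
\]
The numbers $2\alpha_*\vartheta$, $1/\vartheta$ and $\alpha_*+1-1/\vartheta$ all equal $2-\sqrt2$. Therefore
\begin{equation}\label{eq:par}
a_{j+1}^2=10^8/\Lambda_{j-1}=10^4a_j\Lambda_{j-1}/\Lambda_j\qquad(j\ge1).
\end{equation}
Since $1<\vartheta<2$, the quantities
\begin{equation}\label{eq:small}
4^ja_j,\qquad a_{j+1}/a_j,\qquad2^ja_j^2/a_{j+1},\qquad\lambda_{j-1}/\lambda_j
\end{equation}
tend to zero as $\Lambda\to\infty$, uniformly in $j\ge1$. Below, implicit constants do not depend on $j$ or $\Lambda$.

For a trigonometric polynomial $g$, let $\|g\|$ be the sum of the moduli of the Fourier coefficients of its components. This norm is submultiplicative and dominates the supremum norm.

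\begin{lemma}\label{lem:nash}
For large $\Lambda$ there are trigonometric polynomials $Y^j,R^j:\T^2\to\C^2$, with $Y^0=R^0=0$ and $w^j:=Y^j-Y^{j-1}$ for $j\ge1$, such that:
\begin{enumerate}
\item[(i)] $\sum_{k=1}^2\pa_k\big(f_k(Y^j)+R^j_ke_k\big)=0$, $\|R^j\|\le a_{j+1}^2$, and one component of $R^j$ is zero;
\item[(ii)] $\|w^j\|\le2a_j$, and $|w^j|\ge a_j/2$ at every point;
\item[(iii)] the frequencies $\kappa\in\mathbb Z^2$ of $Y^j$ and $R^j$ satisfy $|\kappa|_\infty\le5\lambda_j$, and those of $w^j$ satisfy $|\kappa|_\infty\ge\lambda_j/2$ and $|\kappa_1|,|\kappa_2|\ge\lambda_{j-1}$.
\end{enumerate}
The limit $Y=\lim Y^j$ solves \eqref{eq:static} and belongs to $C^{0,\alpha_*}(\T^2)$.
\end{lemma}

\begin{proof}
The equation in (i), for a pair $(y,R)$, reads
\begin{equation}\label{eq:relaxed}
\pa_1(2y_1+\bar y_1^2+R_1)+\pa_2y_2=0,\qquad\pa_1y_1+\pa_2(2y_2+\bar y_2^2+R_2)=0 .
\end{equation}
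Suppose $(y,R)=(Y^{j-1},R^{j-1})$ has been constructed, so that $\|y\|\le1$. As \eqref{eq:relaxed} is symmetric in the two indices, we may assume $R_2=0$. Write $a=a_j$, $N=5\lambda_{j-1}$, $\lambda=\lambda_j\ge4N$ and $\theta=2\pi(4Nx_1+\lambda x_2)$. Define
\[
W=ae^{i\theta}+\frac{\bar R_1}{2a}e^{-i\theta},\qquad L=2W+2\bar y_1\bar W+\bar W^2-R_1 .
\]
Since $\|R_1\|\le a^2$, we have $\|W\|\le3a/2$ and $|W|\ge a/2$. The slowly varying part of $\bar W^2$ cancels $R_1$:
\[
\bar W^2-R_1=a^2e^{-2i\theta}+\frac{R_1^2}{4a^2}e^{2i\theta}.
\]
Hence $\|L\|\le8a$, and the frequencies of $W$ and $L$ lie in $\{\pm1,\pm2\}(4N,\lambda)+[-2N,2N]^2$. They therefore satisfy
\[
2N\le|\kappa_1|\le10N,\qquad\lambda/2\le|\kappa_2|\le5\lambda/2 .
\]
On these frequencies the multiplier $\mathcal T=-\pa_2^{-1}\pa_1$ has norm at most $20N/\lambda$. Put $W'=\mathcal TL$ and
\[
w^j=(W,W'),\qquad R^j_1=0,\qquad R^j_2=\mathcal TW-2W'-2\bar y_2\overline{W'}-\overline{W'}^{\,2}.
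\]
The left sides of \eqref{eq:relaxed} change by $\pa_1L+\pa_2W'=0$ and by $\pa_1W+\pa_2\mathcal TW=0$. So the equation in (i) persists. Next, $\|W'\|\le160aN/\lambda\le a/2$, and by \eqref{eq:par}
\[
\|R^j\|\le30\,aN/\lambda+5\|W'\|\le830\,aN/\lambda\le8300\,a_j\Lambda_{j-1}/\Lambda_j\le a_{j+1}^2 .
\]
This proves (i) and (ii), and (iii) follows from the frequency bounds above.

By (ii), $Y^j$ converges uniformly, and by (i) the limit solves \eqref{eq:static}. Finally, $\Lambda_{j+1}\ge2\Lambda_j$, so
\[
|Y(x+h)-Y(x)|\lesssim\sum_j\Lambda_j^{-\alpha_*}\min\{1,\Lambda_j|h|\}\lesssim|h|^{\alpha_*}.\qedhere
\]
\end{proof}

\subsubsection{A differential inclusion}
From now on $\Omega=(0,1)\times\T^3$. Let $\mathbb M\cong\R^{11}$ be the space of real $3\times4$ matrices $X$, with columns indexed by $0,\dots,3$, such that $X_{30}=0$. Divergences are taken row by row in space-time. The next lemma is a variant of the Baire category argument of \cite{DS10}.

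\begin{lemma}\label{lem:baire}
Let $\gamma:\Omega\times[0,2\pi]\to\mathbb M$ be bounded and continuous, and let $K_z=\gamma(z,[0,2\pi])$. Suppose $0\in\operatorname{int}\co K_z$ for every $z$. Then there is $X\in L^\infty(\Omega;\mathbb M)$ with $\dv X=0$ and $X(z)\in K_z$ a.e.
\end{lemma}

\begin{proof}
The set $\{(z,X):X\in\operatorname{int}\co K_z\}$ is open, because the support function of $K_z$ depends continuously on $z$. Let $\mathcal X_0$ be the set of divergence-free fields in $C_c^\infty(\Omega;\mathbb M)$ whose graph lies in this set. It contains $0$. Let $D(X)=\int_\Omega\dist(X(z),K_z)^2dz$. We claim that for each $X\in\mathcal X_0$ there are $X^\lambda\in\mathcal X_0$ such that, as $\lambda\to\infty$,
\begin{equation}\label{eq:pert}
X^\lambda\rightharpoonup X\ \text{ in }L^2,\qquad\liminf\|X^\lambda-X\|_{L^2}^2\ge cD(X),
\end{equation}
with an absolute constant $c>0$.

Fix $z_0$ with $X(z_0)\notin K_{z_0}$. By Carath\'eodory's theorem, $X(z_0)$ is a convex combination of $12$ points of $K_{z_0}$. If $X'$ has the largest weight, then $X(z_0)\pm\frac1{12}(X'-X(z_0))\in\co K_{z_0}$. Halving this segment and perturbing it, we find $B\in\mathbb M$ with nonzero time column such that
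\[
X(z_0)\pm B\in\operatorname{int}\co K_{z_0},\qquad|B|\ge\tfrac1{25}\dist(X(z_0),K_{z_0}).
\]
Take $0\ne\kappa\in\R^4$ with $B\kappa=0$. Its spatial part is nonzero, so there is a purely spatial vector $\mathbf n$ with $\mathbf n\cdot\kappa=1$. Let $0\le\varphi\le1$ be a cutoff supported in a small ball about $z_0$ and equal to $1$ on the ball of half the radius. With $\Phi=\lambda^{-1}\varphi\sin(\lambda\kappa\cdot z)$, the field
\[
(\mathbf n\cdot\nabla\Phi)B-(B\nabla\Phi)\otimes\mathbf n=\varphi\cos(\lambda\kappa\cdot z)B+O(1/\lambda)
\]
is divergence-free and takes values in $\mathbb M$. For every sufficiently small ball and all large $\lambda$, adding it to $X$ gives an element of $\mathcal X_0$. Its squared $L^2$ norm is then at least a fixed multiple of the integral of $\dist(X,K_z)^2$ over the ball. By Vitali's covering theorem, finitely many disjoint such balls carry half of $D(X)$. This proves \eqref{eq:pert}.

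The weak $L^2$ closure $\mathcal X$ of $\mathcal X_0$ is compact and metrisable. The identity map from $\mathcal X$ to $L^2$ with the norm topology is a pointwise limit of continuous maps, namely mollifications. By Baire's theorem it has a point of continuity $X$. Take $X_j\in\mathcal X_0$ converging to $X$ weakly, and hence strongly, so that $D(X_j)\to D(X)$. If $D(X)>0$, then \eqref{eq:pert} and a diagonal argument give a sequence in $\mathcal X_0$ which converges to $X$ weakly but not strongly. So $D(X)=0$.
\end{proof}

\subsubsection{The second solution}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(b)]
Let $\bar U=(Y,0,0)$ with $Y$ from Lemma \ref{lem:nash}. It remains to construct $U$. Throughout, $\Lambda$ is so large that the quantities \eqref{eq:small} are as small as needed.

\emph{Step 1: the components $u$ and $P$.} Fix a smooth $\chi_0:[1,2]\to[0,1]$ equal to $1$ near $1$ and to $0$ near $2$. For $2^{-j}\le t\le2^{1-j}$, $j\ge1$, let $\chi(t)=\chi_0(2^jt)$ and
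\[
u=Y^{j-1}+\chi w^j,\qquad P_k=-\chi'\pa_k^{-1}w^j_k,\qquad g=(1-\chi)a_j^2+a_{j+1}^2 .
\]
Then $u$ and $P$ are smooth on $\Omega$ and satisfy \eqref{eq:u}. By Lemma \ref{lem:nash} and \eqref{eq:par},
\begin{equation}\label{eq:Pbound}
\|P\|\lesssim2^ja_ja_{j+1}^2,\qquad\sum_k\|\chi''\pa_k^{-2}w^j_k\|\lesssim4^ja_ja_{j+1}^2 .
\end{equation}
In particular both quantities are at most $a_{j+1}^2$. Let $(y,p)$ correspond to $(u,P)$, and define, for $k=1,2$,
\[
\Sigma_k=f_k(u)-f_k(y)+\Big[(1-\chi)R^{j-1}_k+\chi R^j_k+\chi(1-\chi)\big(\bar w^j_k\big)^2+\chi''\pa_k^{-2}w^j_k\Big]e_k .
\]
Since $f_k$ is quadratic,
\[
f_k(u)+\chi(1-\chi)\big(\bar w^j_k\big)^2e_k=(1-\chi)f_k(Y^{j-1})+\chi f_k(Y^j).
\]
We also have $|f_k(u)-f_k(y)|\lesssim|P|^2$. Lemma \ref{lem:nash} now gives
\begin{equation}\label{eq:sub}
\pa_tP+\sum_{k=1}^2\pa_k\big(f_k(y)+\Sigma_k\big)=0,\qquad|\Sigma|\le5g .
\end{equation}

\emph{Step 2: the moduli of the $Z_l$.} With $H_1$ as in \eqref{eq:HQ}, define $\varrho$ by
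\[
8\varrho=-H_1+\tfrac12(1-\chi^2)|w^j|^2+\tfrac12\sum_{j'>j}|w^{j'}|^2 .
\]
Both $\Sigma$ and $\varrho$ are continuous on $\Omega$, since the formulas match at the times $2^{-j}$. By Lemma \ref{lem:nash}(ii), $8\varrho\ge g/8-a_{j+1}^4\ge g/16$. We may therefore define continuous functions $\rho_l>0$ by
\[
\rho_l^2=\varrho+\frac{S^l\cdot\Sigma}{2\Gamma}\ge\frac g{128}-\frac{5g}{1280}=\frac g{256}.
\]
They satisfy $\rho_l\lesssim a_j$.

Suppose that $|Z_l|=\rho_l$ for all $l$. By the choice of the $S^l$, we then have $s_k(Z)=\Sigma_k$ and $\frac12|Z|^2=8\varrho$. Thus \eqref{eq:sub} is \eqref{eq:P}, and
\begin{equation}\label{eq:Hval}
H(U)=\tfrac12|Y^{j-1}|^2+\chi\,Y^{j-1}\cdot w^j+\tfrac12\sum_{j'\ge j}|w^{j'}|^2 .
\end{equation}

\emph{Step 3: the entropy flux.} Let $\phi=\sum_kP_k\cdot\pa_kY^{j-1}_k$. Its frequencies satisfy $|\kappa|\ge\lambda_j/4$, and $\|\phi\|\lesssim a_{j+1}^2\Lambda_{j-1}$. Set $I_3=0$ and
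\[
I_k=(Y_k^{j-1}-y_k)\cdot P_k-2p\cdot\Sigma_k-\pa_k\Delta^{-1}\phi,\qquad k=1,2 .
\]
These functions are continuous on $\Omega$, as they vanish near the times $2^{-j}$. The function \eqref{eq:Hval} is continuous, and its time derivative is $-\sum_kY_k^{j-1}\cdot\pa_kP_k$. Hence
\[
\pa_tH(U)+\sum_{k=1}^2\pa_k\big(y_k\cdot P_k+2p\cdot\Sigma_k+I_k\big)=0 .
\]
By \eqref{eq:HQ}, equality holds in \eqref{eq:local} provided that, for each $l$,
\begin{equation}\label{eq:cur}
\sum_{k=1}^3\pa_k\Big[\big(1-n_{lk}^{-1}\big)\re Z_l^{n_{lk}}-\delta_{lk}I_k\Big]=0 .
\end{equation}
From \eqref{eq:par}, \eqref{eq:Pbound}, \eqref{eq:sub} and $g\ge a_{j+1}^2$ we obtain
\[
|I_k|\lesssim2^ja_j^2a_{j+1}^2+a_{j+1}^2g+\frac{a_{j+1}^4}{a_j}\le\Big(\frac{2^ja_j^2}{a_{j+1}}+a_{j+1}+\frac{a_{j+1}}{a_j}\Big)g^{3/2}.
\]
So $|I_k|<\rho_l^3/3$ for all $k$ and $l$ when $\Lambda$ is large.

\emph{Step 4: the phases of the $Z_l$.} Fix $l$. For $Z_l=\rho_l(z)e^{i\theta}$, let $\gamma(z,\theta)\in\mathbb M$ be the following matrix. Its first two rows are the real and imaginary parts of the space-time flux in \eqref{eq:Z}. Its third row is the flux in \eqref{eq:cur}, with zero time component. Since $\rho_l>0$, a linear isomorphism $\mathbb M\to\C^4\times\R^3$, depending on $z$, takes $\gamma(z,\theta)$ to
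\[
\big(e^{i\theta},\ e^{-2i\theta},\ e^{-4i\theta},\ e^{-6i\theta},\ \cos3\theta-\tau,\ \cos5\theta,\ \cos7\theta\big).
\]
Here $\tau=3I_l/(2\rho_l^3)$ for $l=1,2$ and $\tau=0$ otherwise, so $|\tau|<1/2$.

The eleven real components are linearly independent functions of $\theta$, and each has mean zero against the positive weight $1+2\tau\cos3\theta$. Every nonzero linear functional therefore takes both signs on this curve. This means that $0$ is an interior point of its convex hull. Lemma \ref{lem:baire} gives a field $X$, and the time column of $X$ defines a measurable function $Z_l$ with $|Z_l|=\rho_l$ a.e.\ which solves \eqref{eq:Z} and \eqref{eq:cur}.

Thus $U=(u,P,Z)$ solves \eqref{eq:u}--\eqref{eq:Z} in $\Omega$, with equality in \eqref{eq:local}. Since $|U|,|\bar U|\lesssim a_1$, both solutions take values in a compact subset of $\cO$. For $t\le2^{1-j}$ we have $|U-\bar U|\lesssim a_j$ a.e. So $U$ attains the data $(Y,0,0)$ uniformly, and its total entropy is constant and equal to the initial one. Hence $U$ is a dissipative solution with the same data as $\bar U$. Finally $U\ne\bar U$ a.e., because $Z\ne0$.

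As $C^{0,\alpha_*}\subset\mathcal B^\alpha_q$ for all $\alpha\le\alpha_*$ and all $q$, parts (a) and (b) together cover every pair $(\alpha,q)$ which violates \eqref{eq:range}.
\end{proof}

\end{document}
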